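\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsfonts,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\dd}{\mathrm d}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Scal}{Scal}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\pin}{pin}
\title[Yau's Ricci pinching problem]{Counterexamples to Yau's Ricci pinching problem\\ in the negative case}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 53C25; Secondary 53C20, 53C21}
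\keywords{Einstein metrics, Ricci pinching, four-manifolds, volume entropy, Einstein orbifolds}

\begin{document}

\begin{abstract}
Yau asked for two constants, depending only on the dimension, such that a
manifold with Ricci curvature between them must carry an Einstein metric.
We show that no negative constants have this property in dimension four.
For every $\varepsilon>0$ there is a closed four-manifold that has a metric
with $-(1+\varepsilon)g\le\Ric_g\le-g$ and has no Einstein metric.
The examples are connected sums of hyperbolic manifolds with $\CP^2$, and
their geometry is bounded uniformly in $\varepsilon$. They are built from
$U(2)$-invariant Einstein metrics by letting one parameter vary slowly with
the logarithm of the radius. The same construction resolves the
$\Z_2$ singularities of any compact Einstein four-orbifold with a Ricci
error that tends to zero uniformly. For $S^4/\Z_2$ this answers a question
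of Ozuch.
\end{abstract}
\maketitle

\section{Introduction}
\label{sec:introduction}

Hamilton proved that a closed three-manifold of positive Ricci curvature
carries an Einstein metric \cite{Hamilton1982}. By geometrization, so does a
closed three-manifold whose Ricci curvature is close enough to $-1$, since
its sectional curvature is then negative. Among the problems on Ricci
curvature in his 1982 list, Yau asked for a statement of this kind in each
dimension: find constants such that every manifold with Ricci curvature
between them admits an Einstein metric \cite{Yau1982}. We show that in
dimension four no two distinct negative constants will do, however close
they are.

Throughout, $\Ric_g$, $\Rm_g$ and $\Scal_g$ are the Ricci, Riemann and scalar
curvatures of a metric $g$, and tensors are measured with $g$. Hyperbolic
manifolds have sectional curvature $-1$, and closed manifolds are connected.
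The Euler characteristic is $\chi$, the signature is $\tau$, and $\inj$ is
the infimum of the injectivity radius over all points.

\begin{theorem}\label{thm:metric}
There are constants $R_0,C>0$ with the following property. If $X$ is a closed
oriented hyperbolic four-manifold with $\inj(X)\ge R_0$, then
$M=X\#\CP^2$ has a smooth metric $g$ such that
\begin{equation}\label{eq:main}
 \sup_M|\Ric_g+3g|\le\frac{C}{\inj(X)},\qquad
 \sup_M|\Rm_g|\le C,\qquad \inj(M,g)\ge\frac1C.
\end{equation}
\end{theorem}

Sambusetti's obstruction \cite{Sambusetti1998} excludes Einstein metrics on
$X\#\CP^2$. Combining it with the theorem gives the counterexamples.

\begin{corollary}\label{cor:yau}
For every $\varepsilon>0$ there is a closed oriented four-manifold $M$ that
has a metric with
\begin{equation}\label{eq:pinched}
 -(1+\varepsilon)g\le\Ric_g\le-g
\end{equation}
and admits no Einstein metric. Moreover, no closed smooth manifold homotopy
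equivalent to a finite cover of $M$ admits an Einstein metric.
\end{corollary}

\begin{remark}\label{rem:scope}
After rescaling, the corollary rules out every interval
$[\kappa_1,\kappa_2]$ with $\kappa_1<\kappa_2$ and $\kappa_1<0$ in Yau's
problem. The product $S^1\times S^3$ rules out $\kappa_1=0$. We do not decide
the case $\kappa_1>0$. We also make no claim in dimensions five and higher,
where we know of no closed manifold that has been shown to carry no Einstein
metric.
\end{remark}

For positive constants we can show that pinching does not produce a
\emph{nearby} Einstein metric, even on a fixed manifold with bounded diameter
and a lower volume bound. Let $S^4/\Z_2$ be the quotient of the round sphere
by an isometric involution with exactly two fixed points. Ozuch desingularized this
orbifold with Eguchi--Hanson metrics so that $\Ric_g-3g\to0$ in $L^p$, for any
finite $p$. He asked whether $p=\infty$ is possible
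\cite[\S7.3]{Ozuch2022}. The answer is yes, in the following generality.

\begin{theorem}\label{thm:orbifold}
Let $(Z,g_Z)$ be a compact four-dimensional orbifold with
$\Ric_{g_Z}=\lambda g_Z$, all of whose singular points are modeled on
$\R^4/\{\pm1\}$. Form $M$ by replacing a small ball about each singular point
with the disc bundle of $T^*S^2$, in either orientation. For all large $L$
there are smooth metrics $g_L$ on $M$ with
\[
 \sup_M|\Ric_{g_L}-\lambda g_L|\le\frac{C(Z,g_Z)}{L}.
\]
As $L\to\infty$, they converge to $(Z,g_Z)$ in the Gromov--Hausdorff sense
and in volume. After rescaling, they converge near each exceptional sphere to
the Eguchi--Hanson metric.
\end{theorem}

Two quantitative consequences appear in Section~\ref{sec:consequences}.
The best pinching constants of closed four-manifolds take positive values
accumulating at zero. On one resolution of $S^4/\Z_2$, the limiting volume of
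the metrics $g_L$ is at least three times the volume of any metric with
$\Ric_g=3g$.

Both theorems use metrics of the form
\[
 \frac{\dd r^2}{(1+cr^2)v}+r^2(\sigma_1^2+\sigma_2^2+v\sigma_3^2),
\]
where $\sigma_1,\sigma_2,\sigma_3$ is the standard coframe on $S^3$. For
constant $c$, the Einstein condition is a linear first-order equation for
$v(r)$. Its solutions are the classical Taub--NUT metrics with cosmological
constant; see \cite{PagePope1987}. Closing the metric smoothly over a
two-sphere requires one value of $c$, and matching a space of constant
curvature requires another. We let $c$ depend on $r$ and still solve the
linear equation. Every term of the resulting Ricci error contains a
derivative of $c$ with respect to $\log r$. Passing between the two values
over a logarithmic length $L$ therefore costs only $O(1/L)$.
Section~\ref{sec:local} contains this computation.

For Theorem~\ref{thm:metric} the transition takes place at large radii. It
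deforms the Berger sphere at infinity of an AdS Taub--bolt metric
\cite{PagePope1987,HawkingHunterPage1999} into the round sphere. Slow
interpolation across a wide hyperbolic annulus is an idea of Gromov and
Thurston \cite{GromovThurston1987}, and Farrell and Jones used it to form
connected sums with exotic spheres \cite{FarrellJones1989}. For
Theorem~\ref{thm:orbifold} the transition takes place at small radii, where
it changes the Weyl tensor. Logarithmic cutoffs are a standard way to alter a
jet \cite{BarHanke2022}. The weak effect on the Ricci tensor of a quadratic
Weyl term with a logarithmic radial coefficient is used by Cheng
\cite{Cheng2026}.

Earlier theorems that pass from Ricci pinching to an Einstein metric need
more hypotheses. Compactness arguments give a pinching constant that depends
on global geometric bounds; see \cite[Proposition~3.4]{Anderson1990} and
\cite[Corollary~1.6]{PetersenWei1997}. Min-Oo \cite{MinOo1990} and Ye
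\cite{Ye1993} approached the problem through the Ricci flow, also with
constants depending on more than the dimension. Hamenst\"adt and J\"ackel,
following Tian, obtain constants independent of diameter and volume
\cite{HamenstadtJackel2022,Jackel2025}. Their hypotheses include negative
sectional curvature and a Ricci error that is small in $L^2$. Our examples
show that pointwise pinching does not suffice, even with uniform bounds on
the injectivity radius and on all derivatives of the curvature.

The almost Einstein metrics obtained by Dehn filling
\cite{Anderson2006,Bamler2012}, and those on the branched covers in
\cite{FinePremoselli2020}, can be perturbed to Einstein metrics. In the other
direction, Biquard \cite{Biquard2013} and Ozuch \cite{Ozuch2022,Ozuch2024}
found obstructions to Einstein metrics near a given orbifold. In particular,
$S^4/\Z_2$ is not a limit of smooth Einstein four-manifolds \cite{Ozuch2024}.
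By Theorem~\ref{thm:orbifold}, these obstructions at $\Z_2$ points disappear
as soon as any uniform error in the Einstein equation is allowed.

\section{The obstruction from volume entropy}
\label{sec:obstruction}

On a closed oriented Riemannian four-manifold, the Gauss--Bonnet and
signature formulas combine to give
\begin{equation}\label{eq:gauss-bonnet}
 2\chi(M)\pm3\tau(M)=\frac1{4\pi^2}\int_M
 \Bigl(2|W_\pm|^2+\frac{\Scal_g^2}{24}-\frac{|\Ric_g^\circ|^2}{2}\Bigr)
 \,\dd V_g;
\end{equation}
see \cite[Chapter~6]{Besse1987}. Here $\Ric_g^\circ$ is the trace-free Ricci
tensor, and $W_\pm$ are the two halves of the Weyl tensor, normed as
endomorphisms of $\Lambda^2_\pm$. For a closed oriented hyperbolic
four-manifold $X$, it follows that
\begin{equation}\label{eq:hyperbolic}
 \tau(X)=0,\qquad \Vol(X)=\frac{4\pi^2}{3}\chi(X).
\end{equation}

Let $h(g)$ be the exponential growth rate of the volume of balls in the
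universal cover of $(M,g)$. The theorem of Besson, Courtois and Gallot
\cite{BCG1995} states that if $M$ has a continuous map of degree $d\ge1$ to
$X$, then
\begin{equation}\label{eq:bcg}
 h(g)^4\Vol(M,g)\ge3^4d\Vol(X)
\end{equation}
for every metric $g$ on $M$. The next proposition is Sambusetti's argument
\cite{Sambusetti1998}, with the pinching constant kept in the estimates.

\begin{proposition}\label{prop:obstruction}
Let $X$ be a closed oriented hyperbolic four-manifold, and let $M$ be a
closed smooth manifold homotopy equivalent to a finite cover of $X\#\CP^2$.
If a metric on $M$ satisfies \eqref{eq:pinched} with $\varepsilon\ge0$, then
\[
 \varepsilon\ge\frac1{4\chi(X)}.
\]
Furthermore, $M$ admits no Einstein metric.
\end{proposition}

\begin{proof}
Let $d$ be the degree of the cover. With a suitable orientation, $M$ maps to
$X$ with degree $d$, and $\chi(M)=d(\chi(X)+1)$ and $\tau(M)=d$. Thus
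\begin{equation}\label{eq:deficit}
 2\chi(M)-3\tau(M)=2d\chi(X)-d.
\end{equation}

Since $\chi(X)\ge1$, we may assume $\varepsilon\le1/2$. Rescale the metric so
that the eigenvalues of its Ricci tensor lie in $[-3,-3(1-\eta)]$, where
$\eta=\varepsilon/(1+\varepsilon)\le\varepsilon$. Bishop's inequality gives
$h(g)\le3$, so $\Vol(M,g)\ge d\Vol(X)$ by \eqref{eq:bcg}. Each eigenvalue is
within $3\eta/2$ of the midpoint of the interval, and hence
$|\Ric_g^\circ|^2\le9\eta^2$. Therefore
\[
 \frac{\Scal_g^2}{24}-\frac{|\Ric_g^\circ|^2}{2}
 \ge6(1-\eta)^2-\frac92\eta^2\ge6(1-2\eta)\ge0.
\]
Now \eqref{eq:gauss-bonnet} and \eqref{eq:hyperbolic} give
\[
 2\chi(M)-3\tau(M)\ge\frac{6(1-2\eta)}{4\pi^2}\,d\Vol(X)
 =2d\chi(X)(1-2\eta).
\]
Comparison with \eqref{eq:deficit} yields $4\eta\chi(X)\ge1$, which proves
the lower bound.

An Einstein metric with negative constant would satisfy \eqref{eq:pinched}
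with $\varepsilon=0$ after rescaling. One with nonnegative constant would
have $h(g)=0$, contrary to \eqref{eq:bcg}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:yau}, given Theorem~\ref{thm:metric}]
Fix a closed oriented hyperbolic four-manifold \cite{Borel1963} and a number
$R\ge R_0$. Only finitely many nontrivial conjugacy classes in its
fundamental group contain loops of length at most $2R$. This group is finitely
generated and linear, hence residually finite, so a normal subgroup of finite
index misses all those classes. The corresponding cover $X$ has
$\inj(X)\ge R$.

Let $g$ be the metric of Theorem~\ref{thm:metric} on $X\#\CP^2$ and put
$\delta=C/R$. For large $R$ we have $\delta<3$ and
$2\delta/(3-\delta)\le\varepsilon$. Then $(3-\delta)g$ satisfies
\eqref{eq:pinched}. The nonexistence statements are contained in
Proposition~\ref{prop:obstruction}.
\end{proof}

\section{A local model with small Ricci error}
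\label{sec:local}

Let $\sigma_1,\sigma_2,\sigma_3$ be left-invariant one-forms on $S^3$ with
$\dd\sigma_1=2\sigma_2\wedge\sigma_3$ and its cyclic permutations. They are
orthonormal for the unit round metric, and $\sigma_3$ is a connection form
for a Hopf fibration. For $k\in\{1,2\}$, let $N_k$ be the plane bundle
associated with the circle bundle $S^3/\Z_k\to S^2$. Thus $N_1$ is
diffeomorphic to the complement of a point in $\CP^2$, and $N_2$ to $T^*S^2$.

For functions $c$ and $v$ of a variable $r>0$, put
\begin{equation}\label{eq:ansatz}
 p=1+cr^2,\qquad
 g_{c,v}=\frac{\dd r^2}{pv}+r^2(\sigma_1^2+\sigma_2^2+v\sigma_3^2).
\end{equation}
This is a metric wherever $p$ and $v$ are positive. The choice
$c=-\lambda/3$, $v=1$ gives the metric $\bar g_\lambda$ of constant curvature
$\lambda/3$ in polar coordinates. We write $D=r\,\dd/\dd r$, so that
\begin{equation}\label{eq:Dp}
 Dp=2(p-1)+r^2Dc.
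\end{equation}

\begin{lemma}\label{lem:ricci}
The Ricci tensor of $g_{c,v}$ is diagonal in the coframe
$\dd r,\sigma_1,\sigma_2,\sigma_3$. Its eigenvalues
$\mu_0,\mu_1,\mu_2,\mu_3$, in this order, satisfy $\mu_1=\mu_2$ and
\begin{align}
 r^2\mu_1&=4-pDv-\bigl(3p+1+\tfrac12r^2Dc\bigr)v,\label{eq:mu1}\\
 r^2\mu_3&=-\tfrac12pD^2v-\bigl(2p+\tfrac14Dp\bigr)Dv
           -\bigl(2p-2+\tfrac12Dp\bigr)v,\label{eq:mu3}\\
 \mu_0&=\mu_3-vDc.\label{eq:mu0}
\end{align}
If $\mu_1$ equals a constant $\lambda$ on an interval, then on that interval
\begin{equation}\label{eq:error}
 \mu_3-\lambda=\tfrac32vDc+\tfrac12Dv\,Dc+\tfrac14vD^2c.
\end{equation}
\end{lemma}

\begin{proof}
A metric $\dd t^2+a(t)^2(\sigma_1^2+\sigma_2^2)+b(t)^2\sigma_3^2$ has diagonal
Ricci tensor, given by the standard formulas
\begin{align*}
 \mu_0&=-2\frac{a''}a-\frac{b''}b,\\
 \mu_1=\mu_2&=-\frac{a''}a-\frac{a'^2}{a^2}-\frac{a'b'}{ab}
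              +\frac4{a^2}-\frac{2b^2}{a^4},\\
 \mu_3&=-\frac{b''}b-2\frac{a'b'}{ab}+\frac{2b^2}{a^4};
\end{align*}
see \cite[Chapter~9]{Besse1987}. The terms without derivatives are the Ricci
eigenvalues of the Berger sphere at height $t$. In our case $a=r$,
$b=r\sqrt v$ and $\dd/\dd t=r^{-1}\sqrt{pv}\,D$. Hence $a'=\sqrt{pv}$,
$b'=\sqrt p\,(v+\frac12Dv)$, and
\begin{gather*}
 r^2\frac{a''}a=\tfrac12D(pv),\qquad
 r^2\frac{a'b'}{ab}=p\bigl(v+\tfrac12Dv\bigr),\\
 r^2\frac{b''}b=\tfrac12Dp\,\bigl(v+\tfrac12Dv\bigr)
                +p\bigl(Dv+\tfrac12D^2v\bigr).
\end{gather*}
Substitution gives \eqref{eq:mu3}, together with
\[
 r^2\mu_1=4-pDv-\bigl(2p+2+\tfrac12Dp\bigr)v,\qquad
 r^2(\mu_0-\mu_3)=(2p-2-Dp)v.
\]
By \eqref{eq:Dp}, these are \eqref{eq:mu1} and \eqref{eq:mu0}.

If $\mu_1=\lambda$, applying $D$ to \eqref{eq:mu1} gives
\[
 -pD^2v=2\lambda r^2+\bigl(Dp+3p+1+\tfrac12r^2Dc\bigr)Dv
 +\bigl(3Dp+r^2Dc+\tfrac12r^2D^2c\bigr)v.
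\]
Inserting this into \eqref{eq:mu3}, we find
\[
 r^2(\mu_3-\lambda)=\tfrac14\bigl(Dp-2(p-1)+r^2Dc\bigr)Dv
 +\bigl(Dp-2(p-1)+\tfrac12r^2Dc+\tfrac14r^2D^2c\bigr)v.
\]
Another use of \eqref{eq:Dp} proves \eqref{eq:error}.
\end{proof}

By \eqref{eq:mu1}, the condition $\mu_1=\lambda$ is the linear equation
\begin{equation}\label{eq:ode}
 Dv+\alpha v=\beta,\qquad
 \alpha=\frac{4+(3c+\frac12Dc)r^2}{1+cr^2},\qquad
 \beta=\frac{4-\lambda r^2}{1+cr^2}.
\end{equation}
We solve it starting from a zero of $v$, where the Hopf circles collapse.

\begin{lemma}\label{lem:bolt}
Let $c$ and $v$ be smooth on an interval $[r_0,r')$ with $r_0>0$. Assume that
$p>0$, that $v>0$ for $r>r_0$, and that
\[
 v(r_0)=0,\qquad \sqrt{p(r_0)}\,Dv(r_0)=2k.
\]
Then the metric $g_{c,v}$ on $(r_0,r')\times S^3/\Z_k$ extends smoothly across
the zero section of $N_k$.
\end{lemma}

\begin{proof}
Take $\rho=\sqrt{r-r_0}$ as the radial coordinate in the fibers. Write
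$v=\rho^2V$, where $V$ is a smooth positive function of $\rho^2$ with value
$Dv(r_0)/r_0$ at $\rho=0$. The connection form $\theta=k\sigma_3$ has integral
$2\pi$ over each circle of $S^3/\Z_k$. With $A=4/(pV)$ and $B=r^2V/k^2$, we
have
\[
 g_{c,v}=B(\dd\rho^2+\rho^2\theta^2)
 +\frac{A-B}{\rho^2}(\rho\,\dd\rho)^2+r^2(\sigma_1^2+\sigma_2^2).
\]
The hypothesis on $Dv(r_0)$ says that $A=B$ at $\rho=0$. All three
coefficients are therefore smooth functions of $\rho^2$. The tensors they
multiply are smooth on $N_k$, and the sum is positive definite along the zero
section.
\end{proof}

For the rest of the paper, $\zeta:\R\to[0,1]$ is a fixed smooth nonincreasing
function that equals $1$ on $(-\infty,0]$ and vanishes on a neighborhood of
$[1,\infty)$. Unless stated otherwise, constants $C$ depend only on $\zeta$.

\begin{proposition}\label{prop:local}
Let $\lambda\in\R$, $k\in\{1,2\}$ and $0<r_0<r_1<r_2$. Let $c$ be a smooth
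function on $[r_0,er_2]$ such that
\begin{enumerate}
\item[(a)] $p>0$, $2\le\alpha\le5$ and $\frac14\le\beta\le5$;
\item[(b)] $4-\lambda r_0^2=2k\sqrt{p(r_0)}$;
\item[(c)] $c=-\lambda/3$ for $r\ge r_1$.
\end{enumerate}
Let $v$ solve \eqref{eq:ode} with $v(r_0)=0$, and put
$\tilde v=1+\zeta(\log(r/r_2))(v-1)$. Then
\begin{equation}\label{eq:v-bounds}
 \tfrac1{20}\bigl(1-(r_0/r)^5\bigr)\le v,\,\tilde v\le\tfrac52.
\end{equation}
The metric $g=g_{c,\tilde v}$ is smooth on the disc bundle
$\{r\le er_2\}\subset N_k$, equals $\bar g_\lambda$ near its boundary, and
satisfies
\begin{equation}\label{eq:local-error}
 |\Ric_g-\lambda g|\le C\sup\bigl(|Dc|+|D^2c|\bigr)
 +C\bigl(r_2^{-2}+|\lambda|\bigr)\Bigl(\frac{r_1}{r_2}\Bigr)^3.
\end{equation}
\end{proposition}

\begin{proof}
The solution is
\[
 v(r)=\int_{r_0}^r\beta(s)
 \exp\Bigl(-\int_s^r\alpha(u)\frac{\dd u}u\Bigr)\frac{\dd s}s.
\]
By (a), the exponential lies between $(s/r)^5$ and $(s/r)^2$. This proves
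\eqref{eq:v-bounds} for $v$, and hence for $\tilde v$, which is a convex
combination of $v$ and $1$. The equation then gives $|Dv|\le13$.

At $r_0$ we have $pDv=4-\lambda r_0^2$. By (b), Lemma~\ref{lem:bolt} applies.
Near $r=er_2$ we have $c=-\lambda/3$ and $\tilde v=1$, so
$g=\bar g_\lambda$ there.

For $r\le r_2$ we have $\tilde v=v$ and $\mu_1=\mu_2=\lambda$. Equations
\eqref{eq:mu0} and \eqref{eq:error} bound $|\Ric_g-\lambda g|$ by the first
term on the right of \eqref{eq:local-error}.

For $r\ge r_1$, condition (c) gives $\alpha=\beta=3+1/p>3$, and so
\begin{equation}\label{eq:relax}
 D(v-1)=-\alpha(v-1),\qquad |v-1|\le\tfrac32(r_1/r)^3.
\end{equation}
Here $D\alpha=-2(\alpha-3)(4-\alpha)$ is bounded, and
$D^2v=(\alpha^2-D\alpha)(v-1)$. Consequently $w=\tilde v-1$ satisfies
\[
 |w|+|Dw|+|D^2w|\le C(r_1/r_2)^3\qquad\text{for }r\ge r_2.
\]
The formulas \eqref{eq:mu1}--\eqref{eq:mu0} are affine in $v$. When
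$c=-\lambda/3$, they give $\mu_i=\lambda$ for $v=1$. Thus, for $r\ge r_2$,
each eigenvalue of $\Ric_g-\lambda g$ is a linear combination of $w$, $Dw$
and $D^2w$, whose coefficients are fixed linear combinations of $r^{-2}$ and
$\lambda$. This gives the second term in \eqref{eq:local-error}.
\end{proof}

\section{The metric on the connected sum}
\label{sec:global}

Take $\lambda=-3$ and $k=1$. For a large parameter $L$, set
\begin{equation}\label{eq:negative-data}
 r_0=\sqrt{2/3},\qquad r_1=e^L,\qquad r_2=e^{2L},\qquad
 c(r)=1+11\,\zeta\Bigl(\frac{\log r}L\Bigr).
\end{equation}
Then $1\le c\le12$, with $c=12$ for $r\le1$ and $c=1$ for $r\ge r_1$.
For each $j\ge1$ we have $|D^jc|\le C_jL^{-j}$. Fix $L_0\ge1$ so that
$-2\le Dc\le0$ whenever $L\ge L_0$.

\begin{lemma}\label{lem:cap}
For $L\ge L_0$, the data \eqref{eq:negative-data} define a smooth complete
metric $G_L=g_{c,\tilde v}$ on $N_1$ with
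\[
 |\Ric_{G_L}+3G_L|\le C/L.
\]
A neighborhood of $\{r\ge er_2\}$ is isometric to a neighborhood of the
complement of an open ball in hyperbolic space. This ball has radius less
than $2L+2$.
\end{lemma}

\begin{proof}
We verify the hypotheses of Proposition~\ref{prop:local}. With weights
proportional to $1$ and $cr^2$, the coefficient $\alpha$ is a weighted mean
of $4$ and $3+Dc/(2c)\in[2,3]$. With the same weights, $\beta$ is a weighted
mean of $4$ and $3/c\in[\frac14,3]$. This proves (a). At the inner endpoint,
$p(r_0)=9$ and $4+3r_0^2=6$, which is (b). Condition (c) holds by definition.

Estimate \eqref{eq:local-error} bounds the Ricci error by $C/L+Ce^{-3L}$.
Extend the metric to $r\ge er_2$ by taking $c=\tilde v=1$. There it equals
\[
 \frac{\dd r^2}{1+r^2}+r^2(\sigma_1^2+\sigma_2^2+\sigma_3^2),
\]
the hyperbolic metric in which $r$ is the hyperbolic sine of the distance to
the center. The bound on the radius follows from $\sinh(2L+2)>e^{2L+1}$.
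\end{proof}

Put $R_0=2L_0+4$. Given a closed oriented hyperbolic four-manifold $X$ with
$\inj(X)\ge R_0$, define $L$ by
\begin{equation}\label{eq:L}
 2L+4=\inj(X).
\end{equation}
Choose a point of $X$. Remove the embedded ball $\{r<er_2\}$ about it, and
insert the disc bundle $\{r\le er_2\}\subset(N_1,G_L)$. By
Lemma~\ref{lem:cap}, the two metrics join smoothly. The disc bundle is the
complement of an open ball in $\CP^2$, and the gluing map is an isometry of
round three-spheres. After composing that map with a reflection if necessary,
we obtain a smooth metric $g$ on $M=X\#\CP^2$ with
\begin{equation}\label{eq:global-error}
 \sup_M|\Ric_g+3g|\le C/L.
\end{equation}

\section{Uniform bounds for the curvature and injectivity radius}
\label{sec:geometry}

The remaining assertions of Theorem~\ref{thm:metric} come from estimates on
the model $(N_1,G_L)$.

\begin{proposition}\label{prop:geometry}
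There are constants $C$ and $C_j$, independent of $L\ge L_0$, such that
\[
 |\nabla^j\Rm_{G_L}|\le C_j,\qquad
 |\nabla^j(\Ric_{G_L}+3G_L)|\le C_j/L\qquad(j\ge0),
\]
and every unit ball in $(N_1,G_L)$ has volume at least $1/C$.
\end{proposition}

\begin{proof}
On the compact set $\{r\le1\}$, the metric is Einstein and does not depend on
$L$. On $\{r\ge er_2\}$ it is hyperbolic. For the derivative bounds it is
enough to consider $1\le r\le er_2$.

Call a family of functions on this interval \emph{controlled} if, for every
$j\ge0$, its image under $D^j$ is bounded independently of $L$. Sums,
products and $D$-derivatives of controlled families are controlled. So are
reciprocals and square roots of controlled families with a uniform positive
lower bound. The functions $1/r$, $c$, $LDc$ and $\zeta(\log(r/r_2))$ are
controlled. Hence so are
\[
 q=\frac p{r^2}=c+r^{-2}\in[1,13],\qquad
 \alpha=\frac{4r^{-2}+3c+\frac12Dc}q,\qquad
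 \beta=\frac{4r^{-2}+3}q.
\]
Starting from \eqref{eq:v-bounds} and differentiating \eqref{eq:ode}
repeatedly, we see that $v$ and $\tilde v$ are controlled. Also
$\tilde v\ge1/40$, because $r_0^5<1/2$.

Let $E_1,E_2,E_3$ be dual to $\sigma_1,\sigma_2,\sigma_3$. The fields
\[
 F_0=\sqrt{q\tilde v}\,D,\qquad F_1=\frac{E_1}r,\qquad
 F_2=\frac{E_2}r,\qquad F_3=\frac{E_3}{r\sqrt{\tilde v}}
\]
form an orthonormal frame. Up to sign, the nonzero coefficients of their
brackets are
\[
 \sqrt{q\tilde v},\qquad
 \sqrt{q\tilde v}\Bigl(1+\frac{D\tilde v}{2\tilde v}\Bigr),\qquad
 \frac{2\sqrt{\tilde v}}r,\qquad \frac2{r\sqrt{\tilde v}}.
\]
These are controlled, so the connection coefficients are controlled by the
Koszul formula. It follows that $\Rm_{G_L}$ has controlled components, and
that covariant differentiation preserves this property. This proves the
first estimate.

On $[1,r_2]$, equations \eqref{eq:mu0} and \eqref{eq:error} show that every
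$D$-derivative of $\mu_i+3$ is $O(1/L)$. On $[r_2,er_2]$, repeated
differentiation of \eqref{eq:relax} gives $D^j(\tilde v-1)=O(e^{-3L})$ for
each $j$. By the last paragraph of the proof of Proposition~\ref{prop:local},
the same bound holds for $D^j(\mu_i+3)$. Thus $L(\Ric_{G_L}+3G_L)$ has
controlled components, which proves the second estimate.

Finally, for all $r\ge1$ we have $1+r^2\le p\le12(1+r^2)$ and
$1/40\le\tilde v\le5/2$. The metrics $G_L$ are therefore uniformly
bi-Lipschitz to the single metric $G_{L_0}$. Outside a compact set, that
metric is the exterior of a ball in hyperbolic space, so its balls of any
fixed radius have volume bounded below. The volume estimate follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:metric}]
Use the metric $g$ of Section~\ref{sec:global}. Since $L\ge1$, equation
\eqref{eq:L} gives $L\ge\inj(X)/6$. The first estimate in \eqref{eq:main}
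then follows from \eqref{eq:global-error}.

The removed ball has radius less than $\inj(X)-2$. A unit ball of $M$ that
meets the inserted disc bundle is therefore isometric to a unit ball of
$(N_1,G_L)$. Every other unit ball is isometric to a unit ball of hyperbolic
space. Proposition~\ref{prop:geometry} gives a uniform bound on $|\Rm_g|$ and
a uniform positive lower bound on the volumes of unit balls. By the theorem
of Cheeger, Gromov and Taylor \cite[\S4]{CGT1982}, these two bounds imply a
uniform positive lower bound on the injectivity radius.
\end{proof}

\section{Orbifold limits and further consequences}
\label{sec:consequences}

For a closed manifold $M$, let $\pin(M)$ be the infimum of all
$\varepsilon\ge0$ for which some metric on $M$ satisfies \eqref{eq:pinched}.
Lohkamp proved that in each dimension $n\ge3$ this number is bounded by a
constant depending only on $n$ \cite{Lohkamp1994}. In dimension four there is
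no gap between its positive values and zero.

\begin{corollary}\label{cor:quantitative}
Let $X$ be as in Theorem~\ref{thm:metric}, with $R_0$ increased if necessary.
Every finite cover $M$ of $X\#\CP^2$ satisfies
\[
 \frac1{4\chi(X)}\le\pin(M)\le\frac C{\inj(X)}.
\]
There is a sequence of closed four-manifolds $M_j$ without Einstein metrics
such that $\chi(M_j)\to\infty$ and $0<\pin(M_j)=O(1/\log\chi(M_j))$.
\end{corollary}

\begin{proof}
The lower bound is Proposition~\ref{prop:obstruction}. For the upper bound,
lift the metric of Theorem~\ref{thm:metric} and rescale it as in the proof of
Corollary~\ref{cor:yau}. Congruence coverings provide closed oriented
hyperbolic four-manifolds $X_j$ with $\Vol(X_j)\to\infty$ and
$\inj(X_j)\ge a\log\Vol(X_j)$ for a fixed $a>0$ \cite{Murillo2019}. Take
$M_j=X_j\#\CP^2$ and use \eqref{eq:hyperbolic}.
\end{proof}

We turn to Theorem~\ref{thm:orbifold}. The first step makes the curvature
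constant near each singular point. It is not needed for $S^4/\Z_2$.

\begin{lemma}\label{lem:weyl}
Let $g$ be a smooth metric with $\Ric_g=\lambda g$ near the origin of $\R^4$,
written in normal coordinates $x$ and invariant under $x\mapsto-x$. Write
$\bar g_\lambda$ in normal coordinates as well. For large $L$ there is a
smooth invariant metric $\hat g$ that equals $\bar g_\lambda$ for
$|x|\le e^{-2L}$, equals $g$ for $|x|\ge e^{-L}$, and satisfies
\[
 |\hat g-g|\le C(g)|x|^2,\qquad
 |\Ric_{\hat g}-\lambda\hat g|\le C(g)/L.
\]
\end{lemma}

\begin{proof}
Put
\[
 \phi(x)=\zeta\Bigl(2+\frac{\log|x|}L\Bigr),\qquad
 \hat g=g+\phi(\bar g_\lambda-g),
\]
with $\phi(0)=1$. Then $|x||\partial\phi|+|x|^2|\partial^2\phi|\le C/L$.
Both $g$ and $\bar g_\lambda$ have coefficients $\delta_{ij}+O(|x|^2)$, first
derivatives $O(|x|)$, and bounded second derivatives. The same holds for
$\hat g$, uniformly in $L$, and
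\[
 \partial^2\hat g=(1-\phi)\partial^2g+\phi\,\partial^2\bar g_\lambda+O(1/L).
\]
For a metric with these bounds, the coordinate formula for the Ricci tensor
has the form $P(\partial^2g)+O(|x|^2)$, where $P$ is a universal linear map.
Applying this to all three metrics gives, for $|x|\le e^{-L}$,
\[
 \Ric_{\hat g}=(1-\phi)\Ric_g+\phi\Ric_{\bar g_\lambda}+O(1/L+|x|^2)
 =\lambda\hat g+O(1/L).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:orbifold}]
Constants in this proof may depend on $(Z,g_Z)$. Apply Lemma~\ref{lem:weyl}
in a uniformizing chart at each singular point. Then take $k=2$ and
\begin{gather*}
 r_0=e^{-7L},\qquad r_1=e^{-6L},\qquad r_2=e^{-3L},\qquad
 c_0=-\frac\lambda2+\frac{\lambda^2r_0^2}{16},\\
 c(r)=-\frac\lambda3+\Bigl(c_0+\frac\lambda3\Bigr)
      \zeta\Bigl(\frac{\log(r/r_0)}L\Bigr).
\end{gather*}
The function $c$ is bounded, and $|Dc|+|D^2c|\le C/L$. As $L\to\infty$, we
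have $p\to1$ and $\alpha,\beta\to4$ uniformly on $[r_0,er_2]$. Hence
hypothesis (a) of Proposition~\ref{prop:local} holds for large $L$. The
choice of $c_0$ gives $p(r_0)=(1-\lambda r_0^2/4)^2$, which is (b) for large
$L$. Hypothesis (c) holds by definition. We obtain a metric on the disc
bundle of $T^*S^2$ with Ricci error at most
\[
 C/L+Ce^{6L}e^{-9L}\le C'/L.
\]

For $\bar g_\lambda$, the ratio $r/|x|$ tends to $1$ at the origin. The ball
$\{r\le er_2\}$ therefore lies inside $\{|x|<e^{-2L}\}$, where the modified
orbifold metric equals $\bar g_\lambda$. Replace this ball by the disc bundle.
Any isometry of the round $S^3/\Z_2$ can serve as the gluing map, so both
orientations are available. This defines $g_L$ and proves the Ricci estimate.

By \eqref{eq:v-bounds}, a radial segment in the disc bundle has length at
most
\[
 C\int_{r_0}^{er_2}\bigl(1-(r_0/r)^5\bigr)^{-1/2}\,\dd r\le Cr_2.
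\]
The boundary has diameter at most $Cr_2$. The volume form is
$r^3p^{-1/2}\,\dd r\wedge\sigma_1\wedge\sigma_2\wedge\sigma_3$, so the volume
is at most $Cr_2^4$. Together with Lemma~\ref{lem:weyl}, this shows that $g_L$
and $g_Z$ agree outside a fixed finite number of regions whose diameters and
volumes tend to zero in both spaces. Gromov--Hausdorff convergence and volume
convergence follow.

Lastly, use $s=r/r_0$ as the radial variable. On compact subsets of
$[1,\infty)$ we have $p\to1$ and $\alpha,\beta\to4$ with all derivatives.
Thus $\tilde v\to1-s^{-4}$ with all derivatives, and $r_0^{-2}g_L$ converges
to
\[
 \frac{\dd s^2}{1-s^{-4}}
 +s^2\bigl(\sigma_1^2+\sigma_2^2+(1-s^{-4})\sigma_3^2\bigr),
\]
the Eguchi--Hanson metric. The formula in the proof of Lemma~\ref{lem:bolt}
shows that the convergence is smooth across the zero section.
\end{proof}

\begin{corollary}\label{cor:positive}
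There is a closed simply connected four-manifold $M$ with metrics $g_L$ of
uniformly bounded diameter such that
\[
 \sup_M|\Ric_{g_L}-3g_L|\to0,\qquad \Vol(M,g_L)\to\frac{4\pi^2}3,
\]
whereas any metric on $M$ with $\Ric_g=3g$ has volume at most $4\pi^2/9$.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:orbifold} to $S^4/\Z_2$, which has volume $4\pi^2/3$.
Choose the orientations so that both exceptional spheres have
self-intersection $+2$. Then $M$ is the union of two disc bundles over $S^2$
along $\mathbb{RP}^3$. It is simply connected, with $\chi(M)=4$ and
$\tau(M)=2$.

Suppose that $\Ric_g=3g$ on $M$. By Hitchin's theorem, a closed oriented
Einstein four-manifold with positive scalar curvature and $W_-\equiv0$ is
$S^4$ or $\CP^2$ \cite[Theorem~13.30]{Besse1987}. Hence $W_-\not\equiv0$.
For such Einstein manifolds with $W_-\not\equiv0$, Gursky and LeBrun proved
that
\[
 \int_M|W_-|^2\,\dd V_g\ge\int_M\frac{\Scal_g^2}{24}\,\dd V_g;
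\]
this is \cite[Theorem~1]{GurskyLeBrun1999} with the orientation reversed.
Since $\Scal_g=12$, equation \eqref{eq:gauss-bonnet} gives
\[
 2=2\chi(M)-3\tau(M)\ge\frac{18}{4\pi^2}\Vol(M,g).\qedhere
\]
\end{proof}

Corollary~\ref{cor:positive} leaves open whether this manifold carries an
Einstein metric. It shows that a solution of Yau's problem with positive
constants, if there is one in dimension four, cannot be obtained by a small
perturbation of the given metric.

\end{document}
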